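\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{\bf Asymptotic Stability and Drift of Domain Walls\\ in Coupled Gross--Pitaevskii Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Domain walls of the one-dimensional Gross--Pitaevskii system with coupling $\gamma>1$ are known to be orbitally stable, with position and phases growing at most linearly in time. We prove that they are asymptotically stable in the energy space if $\gamma$ is close to $1$ or to $3$, and more generally under a spectral condition. For every $\gamma>1$, we prove that the relative phase of the two components stays small forever, and that the position and the common phase obey a d'Alembert formula up to an error of order $t^{1/3}$. The optimal growth exponent of these parameters is $1/2$.
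\end{abstract}

\section{Introduction}

Two immiscible condensates on a line are separated by a {\em domain wall}, a stationary layer across which one component dies out and the other builds up. We study the long-time dynamics near such a layer for the coupled Gross--Pitaevskii (GP) system
\begin{equation}\label{GP}
i\partial_t\psi_j=-\partial_x^2\psi_j+(|\psi_j|^2+\gamma|\psi_k|^2-1)\psi_j,\qquad \{j,k\}=\{1,2\},
\end{equation}
with $\gamma>1$. This is the system of \cite{CPP} with the factor $e^{-it}$ removed. Its energy is
\[
E(\Psi)=\int_\R\Big(|\Psi'|^2+\tfrac12(|\Psi|^2-1)^2+(\gamma-1)|\psi_1\psi_2|^2\Big)dx .
\]
The domain wall is a real stationary solution $U=(u_1,u_2)$ with $U(-\infty)=(0,1)$ and $U(+\infty)=(1,0)$. With $q_j:=u_j^2+\gamma u_k^2-1$, the linearized operators are
\[
L_-=\begin{bmatrix}-\partial_x^2+q_1&0\\0&-\partial_x^2+q_2\end{bmatrix},\qquad
L_+=L_-+2\begin{bmatrix}u_1^2&\gamma u_1u_2\\ \gamma u_1u_2&u_2^2\end{bmatrix}.
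\]
We use the following facts from \cite[Theorems 2.1, 2.4, 3.1]{ABCP} and \cite[Theorem 1.3]{AS}.
\begin{itemize}
\item[(a)] $U$ minimizes $E$ among functions whose moduli have the above limits. It satisfies $u_2(x)=u_1(-x)$, $u_1>0$, $u_1'>0$ and $|U|\le1$, and it is the only stationary solution with these limits and properties.
\item[(b)] For some $\mu\in(0,1)$, $U-U(\pm\infty)$ and its derivatives are $O(e^{-2\mu|x|})$ as $x\to\pm\infty$.
\item[(c)] $L_+\ge0$ on $H^1(\R)$, and its kernel is spanned by $U'$.
\end{itemize}

For $\Psi=U+z$ we write $z=V+iW$, $z_j=v_j+iw_j$ and $\eta_j:=|\psi_j|^2-u_j^2$, and we set
\[
\|z\|_\mH^2:=\|z'\|_{L^2}^2+\|z_1\|_{L^2(\R_-)}^2+\|z_2\|_{L^2(\R_+)}^2,\qquad
d(\Psi):=\|z\|_\mH+\|\eta_1\|_{L^2}+\|\eta_2\|_{L^2}.
\]
Near $U$, the quantity $d(\Psi)$ is equivalent to each of the distances $\rho_R(\Psi,U)$ of \cite{CPP}. If $d(\Psi_0)<\infty$, then \eqref{GP} has a unique global solution with $\Psi-\Psi_0\in C(\R;H^1)$, and $E$ is conserved; see \cite{Zhid} and \cite[Theorem 1.3]{ABCP}. The flow is continuous in $\Psi_0+H^1$ and preserves higher regularity. The differential identities below are therefore derived for smooth solutions and extend by approximation.

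Solutions are described in the frame of the wall:
\begin{equation}\label{dec}
\psi_j(t,x+\alpha(t))=e^{i\theta_j(t)}\big(u_j(x)+z_j(t,x)\big).
\end{equation}
In this notation, the main theorem of Contreras, Pelinovsky and Plum reads as follows.

\begin{Theorem}[\cite{CPP}]\label{T-old}
Let $\gamma>1$. For every small $\eps>0$ there is $\delta>0$ such that, if $d(\Psi_0)\le\delta$, then \eqref{dec} holds with $\sup_t d(U+z(t))\le\eps$ and
\[
|\alpha(t)|+|\theta_1(t)|+|\theta_2(t)|\le C\eps\max\{1,|t|\}.
\]
\end{Theorem}

Asymptotic stability was conjectured in \cite{ABCP}, and we know of no result on it. For the scalar GP equation it was proved for dark solitons in \cite{BGS} and for the black soliton in \cite{GS}. A new proof of the underlying Liouville theorem is given in \cite{KM}, and a direct space-time estimate for gray solitons in \cite{HM}. For coupled systems, the recent work \cite{KMeM} proves orbital stability of scalar solitons with a vanishing second component. Asymptotic stability of magnetic domain walls, for an integrable Schr\"odinger map and weighted data, is proved in \cite{LWZ}. None of these results applies to $U$.

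We improve Theorem \ref{T-old} in two directions. The first result replaces the linear bound by an asymptotic law, for all $\gamma>1$. It involves the initial excess density and the initial current,
\[
n_0:=|\Psi_0|^2-|U|^2,\qquad J_0:=\IM(\bar\Psi_0\cdot\Psi_0').
\]

\begin{Theorem}\label{T-drift}
Let $\gamma>1$. There are $\eps_0,C>0$ such that, if $\eps:=d(\Psi_0)\le\eps_0$, then \eqref{dec} holds with $C^1$ functions $\alpha,\theta_1,\theta_2$ and
\begin{equation}\label{lock}
\sup_{t\in\R}\big[\,d(U+z(t))+|\theta_1(t)-\theta_2(t)|\,\big]\le C\eps .
\end{equation}
Moreover, for $t\ge0$ and $j=1,2$,
\begin{align}
\Big|\alpha(t)-\frac12\int_{-\sqrt2t}^{\sqrt2t}\big(\sqrt2J_0-\sgn(x)\,n_0\big)dx\Big|&\le C\eps(1+t)^{1/3},\label{law1}\\
\Big|\theta_j(t)-\frac1{2\sqrt2}\int_{-\sqrt2t}^{\sqrt2t}\big(\sqrt2\sgn(x)J_0-n_0\big)dx\Big|&\le C\eps(1+t)^{1/3}.\label{law2}
\end{align}
In particular, $|\alpha(t)|+|\theta_1(t)|+|\theta_2(t)|\le C\eps(1+|t|)^{1/2}$ for all $t\in\R$.
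\end{Theorem}

The second and main result is asymptotic stability. It involves the condition
\begin{itemize}
\item[(NR)] for every $\omega>0$, the system $L_+V=\omega W$, $L_-W=\omega V$ has no nonzero solution with $V',W'\in L^2(\R)$.
\end{itemize}
This rules out nonradiating modes, that is, embedded eigenvalues and those resonances at $\omega=\gamma-1$ which emit no sound.

\begin{Theorem}\label{T-main}
There is an open set $\Gamma\subset(1,\infty)$, which contains an interval $(1,\gamma_0)$, the point $3$, and every $\gamma$ satisfying {\rm (NR)}, with the following property. If $\gamma\in\Gamma$ and $\eps=d(\Psi_0)$ is small enough, then the decomposition of Theorem \ref{T-drift} satisfies
\begin{equation}\label{decay}
\int_\R\Big[\int_\R e^{-\mu|x|}\big(|z|^2+|z'|^2\big)dx+\dot\alpha^2+\dot\theta_1^2+\dot\theta_2^2\Big]dt\le C\eps^2 .
\end{equation}
As $t\to\pm\infty$, we have $z(t)\to0$ locally uniformly and weakly in $\mH$, $\eta_j(t)\rightharpoonup0$ in $L^2$, and $\dot\alpha,\dot\theta_1,\dot\theta_2\to0$.
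\end{Theorem}

\begin{remark}
Theorem \ref{T-main} is unconditional for weak segregation and near $\gamma=3$, where $U$ is explicit. The sizes of these two intervals are not computed. We have not proved {\rm (NR)} for all $\gamma>1$, so the conjecture of \cite{ABCP} remains open for the other couplings.
\end{remark}

\begin{remark}
The exponent $1/2$ is optimal. Let $\Psi_0=e^{i\varphi}U$ with $\varphi(0)=0$ and $\varphi'=a(2+|x|)^{-1/2}/\log(2+|x|)$. Then $d(\Psi_0)=O(a)$, and \eqref{law1} gives $\alpha(t)\sim ca\sqrt t/\log t$ with $c>0$. Thus the wall need not have a limiting position. Also, the convergence in Theorem \ref{T-main} cannot hold in the distance $d$ unless $E(\Psi_0)=E(U)$, because energy is conserved.
\end{remark}

\begin{remark}
Several tools are borrowed. The bound on $d$ in \eqref{lock} is implicit in \cite{CPP}. The bound on $\theta_1-\theta_2$ reflects conservation of an untwisted momentum, as in \cite{BGSS}. Our virial functional combines the localized momentum of \cite{BGS} with the exponential weight and the quartic estimate of \cite{KMM,Martel}. Closing a virial estimate by a linear smoothing estimate is an idea of Cuccagna and Maeda, see \cite{CM}. Here their resolvent analysis is replaced by a compactness argument on bounded intervals. Factorizing $L_-$ before applying a virial identity follows \cite{CGNT,Martel,KM}, and a polynomial certificate for a scalar virial form appears in \cite{HM}.
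\end{remark}

Section 2 treats coercivity of the energy and Section 3 the modulation equations. Theorem \ref{T-drift} is proved in Section 4. Sections 5 and 6 contain the virial and linear estimates, which are combined in Section 7 to prove Theorem \ref{T-main}. Appendix A verifies (NR) for $\gamma=3$ and for $\gamma$ close to $1$.

\section{Coercivity of the energy}

Put $p_j:=u_j'/u_j$, $U_1:=(u_1,0)$ and $U_2:=(0,u_2)$. Since $p_j'+p_j^2=q_j$ on $\R$, the functions $p_j$ are bounded. Let $d=d(U+z)$ be small. Then
\begin{equation}\label{basic}
|z(x)|\le Cd(1+|x|)^{1/2},\qquad \|z_1\|_{H^1(\R_-)}+\|z_2\|_{H^1(\R_+)}+\|\eta_j\|_{H^1}\le Cd .
\end{equation}
For the last bound, note that $|\psi_j|-u_j$ is bounded in $H^1$, so $\Psi$ is bounded, and that $\eta_j'=2\RE(\bar\psi_jz_j')+2u_j'v_j$.

In particular, $u_1+z_1$ does not vanish on $\R_+$. There we write
\begin{equation}\label{hydro}
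u_1+z_1=u_1e^{\ell+i\phi},\qquad \ell'+i\phi'=\frac{z_1'-p_1z_1}{u_1+z_1},
\end{equation}
with $|\phi(0)|+\|\ell'\|_{L^2(\R_+)}+\|\phi'\|_{L^2(\R_+)}\le Cd$. Statements on $\R_-$ follow from the symmetry $x\mapsto-x$, $1\leftrightarrow2$.

Fix an even, nonzero, nonnegative $\chi\in C_c^\infty(-1,1)$. We use the constraints
\begin{equation}\label{orth}
\int\chi\,V\cdot U'\,dx=\int\chi u_1w_1\,dx=\int\chi u_2w_2\,dx=0 .
\end{equation}

\begin{Lemma}\label{L-coer}
If $d$ is small, then $E(U+z)-E(U)\le Cd^2$. If in addition \eqref{orth} holds, then $E(U+z)-E(U)\ge C^{-1}d^2$.
\end{Lemma}

\begin{proof}
Expanding as in \cite[Lemma 2.1]{CPP}, we get
\[
E(U+z)-E(U)=\sum_j\int\big(|z_j'|^2+q_j|z_j|^2+\tfrac12\eta_j^2\big)dx+\gamma\int\eta_1\eta_2\,dx=Q_1+Q_2,
\]
where
\[
Q_1:=\|z'\|^2_{L^2}+(\gamma-1)\big(\|z_1\|^2_{L^2(\R_-)}+\|z_2\|^2_{L^2(\R_+)}\big)+\tfrac12\sum_j\|\eta_j\|_{L^2}^2
\]
is comparable to $d^2$. The remainder $Q_2$ consists of $\gamma\int\eta_1\eta_2$ and integrals of $|z_j|^2$ against exponentially decaying weights. The upper bound follows.

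If the lower bound fails, there are $z^n$ satisfying \eqref{orth} with $d_n\to0$ and $\limsup (Q_1+Q_2)/d_n^2\le0$. Along a subsequence, $z^n/d_n\to V+iW$ weakly in $\mH$ and locally uniformly. Then $\eta_j^n/d_n\rightharpoonup2u_jv_j$ in $L^2$, so $V\in H^1$. By \eqref{basic}, this convergence is strong on $\R_-$ for $j=1$ and on $\R_+$ for $j=2$. Hence $Q_2/d_n^2$ passes to the limit, and lower semicontinuity gives
\[
(L_+V,V)_{L^2}+\sum_j\int(w_j'-p_jw_j)^2dx\le0 .
\]
By (c) and \eqref{orth}, $V=W=0$. Thus $Q_2/d_n^2\to0$, which contradicts $Q_1\ge c\,d_n^2$.
\end{proof}

\section{Modulation equations}

\begin{Lemma}\label{L-mod}
If $\eps=d(\Psi_0)$ is small, there are $C^1$ functions $\alpha,\theta_1,\theta_2$ on $\R$, of size $O(\eps)$ at $t=0$, such that \eqref{dec} and \eqref{orth} hold, $d(U+z(t))\le C\eps$, and
\begin{equation}\label{mod}
|\dot\alpha|+|\dot\theta_1|+|\dot\theta_2|\le C\|z\|_{L^2(-1,1)} .
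\end{equation}
\end{Lemma}

\begin{proof}
At $\Psi=U$, the Jacobian of \eqref{orth} with respect to $(\alpha,\theta_1,\theta_2)$ is diagonal, with entries $\int\chi|U'|^2$ and $-\int\chi u_j^2$. The implicit function theorem gives parameters of size $O(d(\Psi))$ for $\Psi$ near $U$. The corresponding translation and rotations change $d$ by at most a constant factor. Since $\Psi\in C^1(\R;H^{-1}_{\rm loc})$, the parameters are $C^1$ in time as long as $d(U+z)$ is small, and
\begin{equation}\label{eqz}
i\partial_tz_j=-z_j''+q_jz_j+(\eta_j+\gamma\eta_k+\dot\theta_j)(u_j+z_j)+i\dot\alpha(u_j+z_j)' .
\end{equation}
Equivalently,
\begin{equation}\label{eqVW}
\partial_tV=L_-W+\dot\alpha U'+F,\qquad -\partial_tW=L_+V+\dot\theta_1U_1+\dot\theta_2U_2+G,
\end{equation}
where
\begin{equation}\label{FG}
|F|+|G|\le C\big(|z|^2+|z|^3+(|\dot\theta_1|+|\dot\theta_2|)|z|+|\dot\alpha||z'|\big).
\end{equation}
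Pairing \eqref{eqVW} with $\chi U'$ and $\chi U_j$ removes the time derivatives and gives \eqref{mod}. Conservation of energy and Lemma \ref{L-coer} give $d(U+z)\le C\eps$. A continuity argument then extends the decomposition to all times.
\end{proof}

\section{Proof of Theorem \ref{T-drift}}

We work in the original frame. For $\rho=|\Psi|^2$ and $J=\IM(\bar\Psi\cdot\Psi')$, system \eqref{GP} gives
\begin{equation}\label{cons}
\partial_t|\psi_j|^2+2\partial_x\IM(\bar\psi_j\psi_j')=0,\qquad \partial_tJ+\partial_x\Sigma=0,
\end{equation}
where
\[
\Sigma=\rho-1-\tfrac12\rho''+e(\Psi),\qquad e(\Psi)=2|\Psi'|^2+\tfrac12(\rho-1)^2+(\gamma-1)|\psi_1\psi_2|^2 .
\]
For $\Psi=U$ we have $\Sigma=0$. Hence, with $n:=\rho-|U(\cdot-\alpha)|^2$, Lemma \ref{L-mod} gives
\begin{equation}\label{stress}
\Sigma=n-\tfrac12n''+\tilde e,\qquad \|n\|_{L^2}+\|J\|_{L^2}+\|\tilde e\|_{L^1}\le C\eps .
\end{equation}

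{\em The phase potential.} For $x\ge\alpha(t)$, the function $\varphi_1:=\theta_1(t)+\phi(t,x-\alpha(t))$ is a continuous phase of $\psi_1$. The difference
\[
J-\varphi_1'=(|\psi_1|^2-1)\varphi_1'+\IM(\bar\psi_2\psi_2')
\]
has norm $O(\eps)$ in $L^1(\alpha(t),\infty)$. Let $\Theta(t,\cdot)$ be the primitive of $J$ such that $\Theta-\varphi_1\to0$ as $x\to+\infty$.

By \eqref{cons}, the distribution $\partial_t\Theta+\Sigma$ does not depend on $x$. To see that it vanishes, pair it with $L^{-1}k(x/L)$, where $k\in C_c^\infty(1,2)$ has integral one, and let $L\to\infty$. The pairing of $\Theta-\varphi_1$ tends to zero locally in $L^1(dt)$. So does that of $\partial_t\varphi_1+\Sigma$, since
\[
\partial_t\varphi_1=(\log|\psi_1|)''+\big((\log|\psi_1|)'\big)^2-(\varphi_1')^2-(|\psi_1|^2+\gamma|\psi_2|^2-1)
\]
and $\Sigma$ are sums of derivatives of order at most two of functions bounded in $L^1+L^2$ on $x>\alpha(t)$.

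Thus $\Theta_x=J$, $\Theta_t=-\Sigma$ and $\Theta(t,\alpha(t))=\theta_1(t)+O(\eps)$. The same construction with $\psi_2$ on the left gives a second potential. It differs from $\Theta$ by a constant, which is $O(\eps)$ by evaluation at $t=0$. Therefore
\begin{equation}\label{Theta}
\Theta(t,\alpha(t))=\theta_j(t)+O(\eps),\qquad j=1,2,
\end{equation}
and \eqref{lock} is proved.

{\em The mass potential.} Let $M[\Psi](x):=\int_{-\infty}^x|\psi_1|^2-\int_x^\infty|\psi_2|^2$ and
\[
\mathcal N(t,x):=M[\Psi(t)](x)-M[U](x-\alpha(t))-\alpha(t).
\]
By \eqref{cons} and \eqref{basic},
\[
\mathcal N_x=n,\qquad \mathcal N_t=-2J+\dot\alpha\big(|U(x-\alpha)|^2-1\big),\qquad \mathcal N(t,\alpha(t))=-\alpha(t)+O(\eps).
\]

{\em Transport.} By \eqref{mod} and \eqref{stress}, the functions $R_\pm:=\mathcal N\pm\sqrt2\,\Theta$ satisfy
\[
(\partial_t\pm\sqrt2\,\partial_x)R_\pm=\pm\tfrac1{\sqrt2}n''+r_\pm,\qquad \|r_\pm\|_{L^1}+\|\partial_xR_\pm\|_{L^2}\le C\eps .
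\]
Mollifying in $x$ at a scale $L\ge1$ changes $R_\pm$ by $O(\eps L^{1/2})$ and makes the right-hand side $O(\eps/L)$, uniformly. Take $L=(1+t)^{2/3}$ and integrate along the characteristic through $(t,\alpha(t))$. Since $R_\pm(0,x)=\int_0^x(n_0\pm\sqrt2J_0)+O(\eps)$, we obtain from \eqref{Theta} that
\[
-\alpha(t)\pm\sqrt2\,\theta_j(t)=\int_0^{\alpha(t)\mp\sqrt2t}(n_0\pm\sqrt2J_0)\,dx+O\big(\eps(1+t)^{1/3}\big).
\]
As $|\alpha(t)|\le C\eps(1+t)$, the Cauchy--Schwarz inequality gives $|\alpha|+|\theta_j|\le C\eps(1+t)^{1/2}$. Removing $\alpha(t)$ from the limit of integration then costs $O(\eps(1+t)^{1/4})$. The sum and difference of the two relations give \eqref{law1} and \eqref{law2}. Negative times follow from the symmetry $\Psi(t)\mapsto\bar\Psi(-t)$. \qed

\section{Virial estimates}

The wall depends continuously on $\gamma$. Indeed, as $\gamma\to\gamma_*$, every local limit of $U$ is a monotone symmetric solution of finite energy, hence the wall for $\gamma_*$ by (a). Monotonicity makes the convergence uniform on $\R$. Since the two equilibria are hyperbolic, $\mu$ and the constants in (b) can be chosen locally uniformly in $\gamma$.

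Define
\[
N^2:=\int e^{-\mu|x|}(|z|^2+|z'|^2)dx,\qquad
D_B:=\int_{-B}^B(|V'|^2+|W'|^2)+\int_0^B|v_1|^2+\int_{-B}^0|v_2|^2 .
\]
The point of the next lemma is that $K$ and $C_0$ do not depend on $B$.

\begin{Lemma}\label{L-vir}
There are $K,C_0,B_0\ge1$, locally uniform in $\gamma$, with the following property. If $B\ge B_0$ and $\eps$ is small enough, depending on $B$ and $\gamma$, then for every bounded time interval $I$,
\begin{equation}\label{vir}
\int_I(D_B+N^2)\,dt\le C_0\int_I\|z\|^2_{H^1(-K,K)}dt+C_B\eps^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $B_0=8/\mu$. Fix a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $\R_-$ and to $1$ on $[1,\infty)$. Put
\[
\zeta:=\chi_0e^{-x/B},\qquad \Phi(x):=\int_0^x\zeta^2,\qquad h:=\zeta z_2,\qquad \varrho:=u_1^2+\eta_1 .
\]
On $\R_+$ we have $0\le\Phi\le\min\{x,B\}$, and the derivatives of $\Phi$ are bounded uniformly in $B$. By (b), \eqref{hydro} and \eqref{mod}, every quadratic term containing a factor $u_2$, $1-u_1$, $p_1$, or a derivative of these, is therefore $O(N^2)$ uniformly in $B$.

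In the variables \eqref{hydro}, the first equation of \eqref{eqz} becomes
\begin{align*}
\partial_t\eta_1&=-2(\varrho\phi')'+\dot\alpha\varrho',\\
\partial_t\phi&=\ell''+2p_1\ell'+\ell'^2-\phi'^2-\eta_1-\gamma\eta_2-\dot\theta_1+\dot\alpha\phi' .
\end{align*}
Using $\eta_1'=2\varrho\ell'+2p_1\eta_1$ and integrating by parts, we find
\begin{align*}
-2\int\Phi\phi'(\varrho\phi')'+\int(\Phi\eta_1)'\phi'^2&=\int\Phi'(\varrho+\eta_1)\phi'^2+O(N^2),\\
-\int(\Phi\eta_1)'(\ell''+\ell'^2)&=\int\Phi'(3\varrho-\eta_1)\ell'^2+\int\Phi''\eta_1\ell'+O(N^2).
\end{align*}
The term with $\dot\theta_1$ integrates to zero, so
\begin{align}
\frac d{dt}\int\Phi\eta_1\phi'={}&\int\zeta^2\Big[(1+2\eta_1)\phi'^2+(3+2\eta_1)\ell'^2+\tfrac12\eta_1^2-\dot\alpha\eta_1\phi'\Big]\nonumber\\
&+\int\Phi''\eta_1\ell'+\gamma\int(\Phi\eta_1)'|z_2|^2+O(N^2).\label{I1}
\end{align}

For the second component we use
\[
\frac d{dt}\int\Phi\IM(\bar z_2z_2')=\RE\int i\partial_tz_2\,(2\Phi\bar z_2'+\Phi'\bar z_2).
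\]
The term $-z_2''$ in \eqref{eqz} contributes
\[
\int2\Phi'|z_2'|^2-\tfrac12\Phi'''|z_2|^2=2\|h'\|_{L^2}^2+\int(\zeta\zeta''-\zeta'^2)|z_2|^2,
\]
and $\zeta\zeta''-\zeta'^2$ is supported in $[0,1]$. The potential contributes $-\int\Phi(q_2+\eta_2+\gamma\eta_1)'|z_2|^2$. Hence
\begin{align}
\frac d{dt}\int\Phi\IM(\bar z_2z_2')={}&2\|h'\|_{L^2}^2+\frac12\int\zeta^2|z_2|^4-\gamma\int\Phi\eta_1'|z_2|^2\nonumber\\
&-\dot\alpha\int\IM(\bar hh')+O(N^2).\label{I2}
\end{align}

We add \eqref{I1} and \eqref{I2}. The terms with $\gamma$ combine into
\[
\gamma\int\zeta^2\eta_1|z_2|^2\ge-\frac14\int\zeta^2\eta_1^2-\gamma^2\int\zeta^2|z_2|^4 .
\]
Let $X:=\int_0^\infty e^{2x/B}|h|^4$. An integration by parts gives
\[
X\le2B\int e^{2x/B}|h|^3|h'|\le2B\|z_2\|_{L^\infty(\R_+)}X^{1/2}\|h'\|_{L^2}.
\]
Therefore $\int\zeta^2|z_2|^4\le X+CN^2\le CB^2\eps^2\|h'\|_{L^2}^2+CN^2$. Since $\Phi''=-2\zeta^2/B$ for $x\ge1$,
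\[
\Big|\int\Phi''\eta_1\ell'\Big|\le\frac18\int\zeta^2(\eta_1^2+\ell'^2)+CN^2 .
\]
The terms with $\dot\alpha$ are at most $C\eps N(\|\zeta\phi'\|_{L^2}+\|h'\|_{L^2})$. Thus, for small $\eps$,
\[
\frac d{dt}\int\Phi\big(\eta_1\phi'+\IM(\bar z_2z_2')\big)\ge\frac1{10}\mathcal V_+-CN^2,
\]
where $\mathcal V_+:=\int\zeta^2(\phi'^2+\ell'^2+\eta_1^2)+\|h'\|_{L^2}^2$. The differentiated quantity is $O(B\eps^2)$. Let $\mathcal V$ be the sum of $\mathcal V_+$ and its analogue on $\R_-$. Then
\begin{equation}\label{V}
\int_I\mathcal V\,dt\le C\int_IN^2dt+C_B\eps^2 .
\end{equation}

It remains to return to $z$. For $x\ge1$ we have $z_2'=e^{x/B}(h'+h/B)$ and $|h(x)|^2\le x\|h'\|_{L^2}^2$. Together with \eqref{hydro}, this gives
\[
\int_{-B}^B|z'|^2+\int e^{-\mu|x|/2}|z'|^2\le C(\mathcal V+N^2).
\]
Next, $2u_1v_1=\eta_1-|z_1|^2$ and $\int_0^B|z_1|^4\le C_B\eps^2(\int_0^B|z_1'|^2+N^2)$. Hence $D_B\le C(\mathcal V+N^2)$ for small $\eps$. Finally, $|z(x)|^2\le Ce^{\mu|x|/2}(\mathcal V+N^2)$, so
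\[
N^2\le\|z\|^2_{H^1(-K,K)}+Ce^{-\mu K/2}(\mathcal V+N^2).
\]
For $K$ large, independently of $B$, these bounds and \eqref{V} give \eqref{vir}.
\end{proof}

\section{Linear estimates}

In this section $V$ and $W$ are complex-valued. For $\omega\in\R$ and $c=(c_0,c_1,c_2)\in\mathbb C^3$, consider
\begin{equation}\label{res}
i\omega V=L_-W+c_0U'+F,\qquad -i\omega W=L_+V+c_1U_1+c_2U_2+G .
\end{equation}

\begin{Lemma}\label{L-lin}
Suppose that {\rm (NR)} holds at $\gamma_*$, and let $K,B_0\ge1$ and $\delta>0$. There are $B\ge\max\{K,B_0\}$, a constant $C$ and a neighborhood of $\gamma_*$ such that, for $\gamma$ in this neighborhood and all $\omega$ and $c$, every $H^2(-B,B)$ solution of \eqref{res} and \eqref{orth} satisfies
\[
\|(V,W)\|^2_{H^1(-K,K)}\le\delta D_B+C\|(F,G)\|^2_{L^2(-B,B)} .
\]
\end{Lemma}

\begin{proof}
Otherwise there is a sequence of solutions with $\gamma\to\gamma_*$, $B\to\infty$ and
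\[
\|(V,W)\|_{H^1(-K,K)}=1,\qquad D_B\le1/\delta,\qquad \|(F,G)\|_{L^2(-B,B)}\to0 .
\]
We omit its index and pass to subsequences freely. The sequence is bounded in $H^1_{\rm loc}$. Pairing \eqref{res} with $\chi U'$ and $\chi U_j$ gives
\begin{equation}\label{c}
|c|\le C\|(V,W,F,G)\|_{L^2(-1,1)} .
\end{equation}

{\bf Case I: $\omega$ converges.} The sequence is then bounded in $H^2_{\rm loc}$ and converges in $H^1_{\rm loc}$. The limit is a nonzero solution of \eqref{res} and \eqref{orth} on $\R$, with $\gamma=\gamma_*$, $F=G=0$ and $D_\infty<\infty$.

If $\omega\ne0$, the pair
\[
V-\frac{c_0}{i\omega}U',\qquad W+\frac{c_1U_1+c_2U_2}{i\omega}
\]
solves \eqref{res} with $c=0$ and has square integrable derivatives. Multiplying its second entry by $-i\sgn\omega$ gives the system in (NR), so the pair vanishes. Then \eqref{orth} gives $V=W=0$.

If $\omega=0$, the first equation gives $u_jw_j'-u_j'w_j=\frac12c_0u_j^2+{\rm const}$. The left-hand side is in $L^2(\R)$, so $c_0$ and the constant vanish. Thus $W=0$ by \eqref{orth}. On $\R_+$, the function $-v_1''+2v_1+c_1$ decays exponentially while $v_1\in L^2$, so $c_1=0$. Likewise $c_2=0$. Now $L_+V=0$ and $V=O(|x|^{1/2})$. The potential of $L_+$ is positive definite at $\pm\infty$, so $V$ decays exponentially. Then $V=0$ by (c) and \eqref{orth}. Either way we have a contradiction.

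{\bf Case II: $|\omega|\to\infty$.} Let $a=V+i\sgn(\omega)W$ and $b=V-i\sgn(\omega)W$. Then
\[
-a''+|\omega|a=r,\qquad -b''-|\omega|b=s,
\]
with $|r|+|s|\le C(|V|+|W|+|c|+|F|+|G|)$. For any cutoff $0\le\xi\le1$,
\begin{align*}
\int\xi(|a'|^2+|\omega||a|^2)&=\tfrac12\int\xi''|a|^2+\RE\int\xi\, r\cdot\bar a,\\
\int\xi(|b'|^2-|\omega||b|^2)&=\tfrac12\int\xi''|b|^2+\RE\int\xi\, s\cdot\bar b .
\end{align*}
These identities first show that $a,b\to0$ in $L^2_{\rm loc}$. By \eqref{c}, $r,s\to0$ in $L^2_{\rm loc}$, so both right-hand sides tend to zero. In particular, $a\to0$ in $H^1_{\rm loc}$.

The function $\mathcal E=|b'|^2+|\omega||b|^2$ satisfies $|(\sqrt{\mathcal E})'|\le|s|$. It therefore converges locally uniformly to a constant $\mathcal E_\infty$, and
\[
\mathcal E_\infty\int\xi=2\lim\int\xi|b'|^2\le4/\delta .
\]
As $\xi$ is arbitrary, $\mathcal E_\infty=0$. Hence $b\to0$ in $H^1_{\rm loc}$, contrary to the normalization.
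\end{proof}

\section{Proof of Theorem \ref{T-main}}

Let $\gamma_*$ satisfy (NR). Take $K,C_0,B_0$ from Lemma \ref{L-vir}, valid near $\gamma_*$, and apply Lemma \ref{L-lin} with $\delta=1/(2C_0)$. This fixes $B$ and a neighborhood of $\gamma_*$. We define $\Gamma$ as the union of these neighborhoods. By Lemmas \ref{L-three} and \ref{L-weak} below, $\Gamma$ contains $3$ and an interval $(1,\gamma_0)$.

Let $\tau(t)$ be a cutoff equal to $1$ on a bounded interval $I$ and supported within distance one of $I$, with $0\le\tau\le1$ and $|\tau'|\le2$. Multiply \eqref{eqVW} by $\tau$ and take the Fourier transform in time. For almost every $\omega$ we obtain \eqref{res} and \eqref{orth} on $(-B,B)$, where the sources are the transforms of $\tau F+\tau'V$ and $\tau G-\tau'W$.

By \eqref{basic}, \eqref{mod} and \eqref{FG}, we have $\|(F,G)\|_{L^2(-B,B)}\le C_B\eps N$. The times outside $I$ contribute $O(\eps^2)$. Lemma \ref{L-lin} and Plancherel's theorem therefore give
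\[
\int_I\|z\|^2_{H^1(-K,K)}dt\le\int_I\Big(\frac{D_B}{2C_0}+C_B\eps^2N^2\Big)dt+C_B\eps^2 .
\]
Inserting this into \eqref{vir}, we find $\int_IN^2dt\le C\eps^2$ for small $\eps$, uniformly in $I$. With \eqref{mod}, this is \eqref{decay}.

For a cutoff $\xi(x)\ge0$, equation \eqref{eqz} shows that $\int\xi|z|^2dx$ and its time derivative are both $O(N^2)$, hence integrable in time. Thus $z(t)\to0$ in $L^2_{\rm loc}$ as $t\to\pm\infty$. The bound \eqref{lock} upgrades this to the stated locally uniform and weak convergences. Finally, $\dot\alpha,\dot\theta_j\to0$ by \eqref{mod}. \qed

\appendix
\section{Absence of nonradiating modes}

Let $(V,W)$ be a real solution of the system in (NR), with $\omega>0$ and $V',W'\in L^2$. Put $A={\rm diag}(\partial_x-p_j)$, so that $L_-=A^*A$, and let $Y:=AW$. Then $A^*Y=\omega V$ and $AL_+A^*Y=\omega^2Y$. Explicitly,
\begin{equation}\label{Y}
h_j^2Y_j-2u_j(u_jY_j+\gamma u_kY_k)''=\omega^2Y_j,\qquad h_j:=-\partial_x^2+p_j^2-p_j' .
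\end{equation}
If $Y=0$, then $V=0$ and hence $W=0$. So it suffices to prove that $Y=0$.

\begin{Lemma}\label{L-asym}
Let $\nu<\min\{\sqrt2,\sqrt{\gamma-1}\}$. As $x\to+\infty$, $Y_1$ and its derivatives are $O(e^{-\nu x})$. The function $Y_2$ converges exponentially, with its derivatives, to a constant, which is zero unless $\omega=\gamma-1$. The symmetric statements hold at $-\infty$.
\end{Lemma}

\begin{proof}
Since $V,W=O(|x|^{1/2})$, they solve the limiting system at $+\infty$ with an exponentially small source. Hence they differ from a solution of that system by an exponentially small term. The limiting system decouples. Its exponents satisfy $\lambda^2=1\pm\sqrt{1+\omega^2}$ for $(v_1,w_1)$ and $\lambda^2=\gamma-1\pm\omega$ for $(v_2,w_2)$. The condition $V',W'\in L^2$ leaves only decaying solutions and, if $\omega=\gamma-1$, a constant in the second block.

The source in the first block is $O(e^{-2\mu x})(|v_1|+|w_1|)+O(u_2)$. We have $u_2=O(e^{-\nu x})$, and the decaying exponent of this block is less than $-\sqrt2$. Iterating variation of constants gives the rate $\nu$. Finally, $p_1\to0$ and $p_2\to-\sqrt{\gamma-1}$ exponentially, with their derivatives.
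\end{proof}

Lemma \ref{L-asym} justifies all integrations by parts below. We write $T=\tanh y$ and $S=\operatorname{sech}y$, and primes now denote derivatives in $y$.

\begin{Lemma}\label{L-three}
Condition {\rm (NR)} holds for $\gamma=3$.
\end{Lemma}

\begin{proof}
With $y=x/\sqrt2$, the wall is $u_{1,2}=\frac12(1\pm T)$. The first equation of \eqref{Y} becomes
\begin{equation}\label{Y3}
Y_1''''-(PY_1')'+QY_1-3(1+T)\big((1-T)Y_2\big)''=4\omega^2Y_1,
\end{equation}
where $P=4+(1-T)^2$ and $Q=2(1-T)^3(2+T)$. By symmetry we may assume $Y_2(y)=\pm Y_1(-y)$. Put $f=e^{y/2}Y_1$ and $g=e^{-y/2}Y_2$. Then $g(y)=\pm f(-y)$, and both functions decay exponentially.

Multiply \eqref{Y3} by $e^{y/2}f'$ and integrate. The right-hand side gives zero. The first three terms give
\[
\int2f''^2+\big(P-\tfrac12P'-\tfrac12\big)f'^2+\big(\tfrac18P'-\tfrac14P''-\tfrac12Q'\big)f^2 .
\]
With $\beta:=-(1+T)(\frac12+T)$, we thus obtain
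\begin{equation}\label{id3}
0=\int\Big[2f''^2+\big(\tfrac{11}2-3T+T^3\big)f'^2+S^2\big(\tfrac{17}4-\tfrac{27}4T-\tfrac32T^2+4T^3\big)f^2\Big]+X,
\end{equation}
where
\[
X=3\int S\big(f''+(\tfrac32-T)f'\big)\big((1+T)g'+\beta g\big).
\]
By reflection, $f'g'$ is even and
\[
\int STf''g'=\tfrac12\int ST(f'g')'=-\tfrac12\int S(1-2T^2)f'g' .
\]
Consequently,
\[
X=3\int S\big(f''+\tfrac12f'\big)(g'+\beta g)+\frac32\int Sf'g'-3\int S^3\big(\tfrac12+T\big)f'g .
\]
By Young's inequality, these three terms are bounded below, respectively, by
\begin{align*}
&-\int\Big[2f''^2+\tfrac12f'^2+\tfrac98S^2g'^2+\tfrac98\big(S^2\beta^2-(S^2\beta)'\big)g^2\Big],\\
&-\frac34\int\big[(1-T)f'^2+(1+T)g'^2\big],\\
&-\int\Big[\tfrac98S^2f'^2+2S^4\big(\tfrac12+T\big)^2g^2\Big].
\end{align*}
Here $S^2\beta^2-(S^2\beta)'=S^2(\frac74+\frac52T-\frac54T^2-T^3+T^4)$. Insert these bounds into \eqref{id3} and change $y$ into $-y$ in the terms containing $f$. This gives
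\[
0\ge\int\big(\tfrac54+\tfrac32T+\tfrac94T^2-T^3\big)g'^2+\frac1{32}\int S^2\big(57+62T-51T^2-28T^3+28T^4\big)g^2 .
\]
The coefficient of $g'^2$ equals $1+\frac14(1+3T)^2-T^3$, which is at least $1$ on $[-1,1]$. Expanding $\int(g'+\frac12S^2g)^2\ge0$ gives $\int g'^2\ge-\int S^2(T+\frac14S^2)g^2$. Hence
\[
0\ge\int S^2\big(49+30T-43T^2-28T^3+28T^4\big)g^2 .
\]
On $[-1,1]$ we have $49-43T^2+28T^4>32$ and $30T-28T^3=2T+28T(1-T^2)>-13$. So $g=0$, and $Y=0$.
\end{proof}

\begin{Lemma}\label{L-weak}
There is $\gamma_0>1$ such that {\rm (NR)} holds for $1<\gamma<\gamma_0$.
\end{Lemma}

\begin{proof}
Let $\kappa=\sqrt{\gamma-1}$ and $y=\kappa x$. We now define $p_j$ and $h_j$ in the variable $y$. The symbol $o(1)$ refers to $\kappa\to0$ and is uniform in $\omega$.

{\em Step 1: the profile.} This limit is studied in \cite{Sourdis}; we derive the bounds that we need. Let $R=|U|$ and $\sigma=(1-R^2)/\kappa^2\ge0$. The stationary equations and their first integral read
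\[
u_j''=(u_k^2-\sigma)u_j,\qquad |U'|^2=u_1^2u_2^2+\tfrac12\kappa^2\sigma^2 .
\]
They imply
\begin{equation}\label{sigma}
(2-\kappa^2\partial_y^2)\sigma=6u_1^2u_2^2+3\kappa^2\sigma^2 .
\end{equation}
Comparison with a unit-length test function varying on the scale $1/\kappa$ gives $E(U)=O(\kappa)$. Since $U$ is uniformly Lipschitz in $x$, it follows that $\|\kappa^2\sigma\|_{L^\infty}\to0$.

For small $\kappa$, the operator $(2-\kappa^2\partial_y^2)^{-1}$ has norm at most one on $L^\infty$, with or without the weight $e^{|y|}$. So \eqref{sigma} and its derivatives can be solved by Neumann series in these spaces. By induction, $u_j$, $\sigma$ and $p_j$ are uniformly bounded in every $C^n$. Any limit satisfies $R=1$ and $|U'|=u_1u_2$. By (a), therefore,
\[
u_{1,2}^2\to\tfrac12(1\pm T),\qquad \sigma\to3u_1^2u_2^2,
\]
uniformly on $\R$, and locally with all derivatives.

Hence $u_2''\ge u_2/4$ for $y\ge y_0$, with $y_0$ independent of $\kappa$, and so $u_2=O(e^{-y/2})$. Then \eqref{sigma} gives $\sigma=O(e^{-|y|})$. The equation $p_1'+p_1^2=u_2^2-\sigma$, with $p_1>0$, gives $p_1=1+O(e^y)$ on $\R_-$. Integrating the equation for $u_1$ from $+\infty$ gives $p_1=O(e^{-y})$ on $\R_+$. These bounds are uniform in $\kappa$ and hold also for the derivatives.

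{\em Step 2: a rotating frame.} With $\Omega=\omega/\kappa^2$, equation \eqref{Y} becomes
\[
h_j^2Y_j-2u_j(u_kY_k)''-2\kappa^{-2}u_j(U\cdot Y)''=\Omega^2Y_j .
\]
Write $Y=g\,{\bf e}+f\,{\bf e}^\perp$, where ${\bf e}=U/R$ and ${\bf e}^\perp=(u_2,-u_1)/R$. Since $U\cdot Y=Rg$ and $R^2=1-\kappa^2\sigma$, Step 1 gives
\begin{equation}\label{gf}
\begin{aligned}
g''''-2\kappa^{-2}g''+\mathcal A_1g+\mathcal Bf&=\Omega^2g,\\
(1-\partial_y^2)^2f+\mathcal A_2f+\mathcal B^*g&=\Omega^2f .
\end{aligned}
\end{equation}
Here $\mathcal A_1,\mathcal A_2$ are symmetric operators of order at most two, and $\mathcal B$ has order at most three. Their coefficients, with all derivatives, are $O(e^{-|y|/2})$ uniformly in $\kappa$.

We claim that $\mathcal A_2$ vanishes in the limit. For the limiting profile we have $p_1=u_2^2$ and $p_2=-u_1^2$, and
\begin{align*}
h_1(u_2f)&=u_2\big[f-f''+2u_1^2(f'-Tf)\big],\\
h_2(u_1f)&=u_1\big[f-f''-2u_2^2(f'-Tf)\big].
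\end{align*}
Since $2u_1u_2=S$, it follows that
\[
(h_1(u_2f))^2+(h_2(u_1f))^2-4((u_1u_2f)')^2=(f-f'')^2 .
\]
The left-hand side is the density of the limiting quadratic form on $f{\bf e}^\perp$, which proves the claim. Thus the coefficients of $\mathcal A_2$ and their derivatives are $o(1)e^{-|y|/3}$.

{\em Step 3: a virial identity.} For $0<m\le1/16$, let
\[
\Phi=\frac{\sinh2my}{2m},\qquad \mathcal D_1=\Phi\partial_y+\tfrac12\Phi',\qquad \mathcal D_2=y\partial_y+\tfrac12,
\]
and put $G_\pm=e^{\pm my}g$ and $\mathcal P=\|G_+'\|_{L^2}^2+\|G_-'\|_{L^2}^2$. By Lemma \ref{L-asym}, $g$ decays like $e^{-\nu|y|}$ for every $\nu<1$, the derivatives of $f$ decay exponentially, and so does $f$ unless $\Omega=1$.

Multiply the equations \eqref{gf} by $\mathcal D_1g$ and $\mathcal D_2f$, integrate and add. The term $(1-\Omega^2)f$ contributes zero in either case. We obtain
\begin{multline}\label{vir2}
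\sum_\pm\|G_\pm''\|_{L^2}^2+(\kappa^{-2}-m^2)\mathcal P+2\|f'\|_{H^1}^2\\
=-\int\big(\mathcal A_1g\,\mathcal D_1g+\mathcal A_2f\,\mathcal D_2f\big)-\int f\,(\mathcal B^*\mathcal D_1-\mathcal D_2\mathcal B^*)g .
\end{multline}
Let $\|\cdot\|_n$ be the $H^n$ norm for the measure $e^{-|y|/4}dy$. The identities
\[
2mg=e^{-my}G_+'-e^{my}G_-',\qquad 2g'=e^{-my}G_+'+e^{my}G_-',
\]
and $g''=e^{-my}G_+''-2mg'-m^2g$ show that
\[
\|g\|_1^2\le C_m\mathcal P,\qquad \|g\|_2^2\le2\|G_+''\|_{L^2}^2+C_m\mathcal P .
\]
Also $\|f\|_2^2\le C(f(0)^2+\|f'\|_{H^1}^2)$.

The commutators $[\mathcal A_j,\mathcal D_j]$ have order two. The operator $\mathcal B^*\mathcal D_1-\mathcal D_2\mathcal B^*$ has order four, and its leading coefficient contains the factor $\Phi-y=O(m^2|y|^3e^{2m|y|})$. After integration by parts, the right-hand side of \eqref{vir2} is therefore at most
\[
Cm^2\|f''\|_{L^2}\|g\|_2+C\|f\|_2\|g\|_1+C\|g\|_1^2+o(1)\|f\|_1^2,
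\]
with $C$ independent of $m$ and $\kappa$. Fix $m$ so small that the first term is absorbed by the left-hand side. Bound the second by $\kappa\|f\|_2^2+C\kappa^{-1}\mathcal P$. This yields
\[
\|f'\|_{H^1}^2+\kappa^{-2}\mathcal P\le o(1)f(0)^2 .
\]
If $Y\ne0$, we may thus normalize $f(0)=1$. Writing $g=e^{\mp my}G_\pm$ on $\R_\pm$, we get
\begin{equation}\label{close}
|f(y)-1|\le o(1)|y|^{1/2},\qquad |g(y)|\le o(1)(1+|y|^{1/2})e^{-m|y|}.
\end{equation}

{\em Step 4: the scaling mode.} Define
\[
M_1=\int_{-\infty}^yu_1^2,\qquad M_2=-\int_y^\infty u_2^2,\qquad Z_j=yu_j+M_j/u_j .
\]
Then $A^*Z=-2\kappa(U+x\partial_xU)$. Since $L_+(U+x\partial_xU)=2U$ and $AU=0$, we have $AL_+A^*Z=0$. By Step 1, $|M_j|/u_j^2\le C(1+|y|)$. Thus $Z_1$ decays exponentially at $-\infty$ and grows at most linearly at $+\infty$, and symmetrically for $Z_2$. Pairing \eqref{Y} with $Z$ gives $\int Y\cdot Z=0$.

On the other hand, $|{\bf e}\cdot Z|\le C(1+|y|)$, while
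\[
{\bf e}^\perp\cdot Z=\frac{u_1u_2}R\Big(\frac{M_1}{u_1^2}-\frac{M_2}{u_2^2}\Big)
\]
is positive, is $O((1+|y|)e^{-|y|/2})$, and is bounded below on $[-1,1]$ uniformly in $\kappa$. By \eqref{close},
\[
\int Y\cdot Z=\int{\bf e}^\perp\cdot Z+o(1)>0
\]
for small $\kappa$. This contradiction shows that $Y=0$.
\end{proof}

\end{document}
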